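\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Echo Chains as a Rayleigh Instability]{Echo Chains as a Rayleigh Instability: Critical Gevrey Radius and Nonlinear Divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Euler equations near the wave $c\cos(x-ty)$ on top of Couette flow. For every $c\neq0$ the linearized equations have a critical Gevrey $2$ radius $\kappa(c)\in(0,\infty)$. Above it all solutions scatter, and below it scattering can fail beyond any prescribed Sobolev index. For $|c|<1$ we compute $\kappa(c)$ as an integral of the growth rates of the Rayleigh equation for the shear flow $y-c\sin y$. Analogous results hold for the model of Deng and Zillinger. For the nonlinear equations we show that, at every radius below $\kappa(c)$, generic perturbations of the wave do not scatter even in $L^2$, and are unbounded in every Sobolev space of positive order.
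\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks how much regularity is consumed by echoes in the 2D Euler equations near Couette flow,
\begin{equation}\label{eq:euler}
\p_t\Omega+y\p_x\Omega+v\cdot\nabla\Omega=0,\qquad v=\nabla^\perp\Delta^{-1}\Omega,\qquad (x,y)\in\T\times\R .
\end{equation}
A chain of echoes amplifies the frequency $\eta$ in $y$ by a factor of the form $\exp(C\sqrt{|\eta|})$, which singles out the Gevrey class $2$. The following works are closest to ours.
\begin{itemize}
\item Bedrossian and Masmoudi \cite{BM} proved inviscid damping for small data that are smoother than Gevrey $2$. Ionescu and Jia \cite{IJ} reached the class $2$ in a channel.
\item Deng and Masmoudi \cite{DM} found data, small in a logarithmically weakened Gevrey $2$ norm, for which $\|\langle\p_x\rangle^{9000}\Omega\|_{L^2}$ is large at some finite time. They raised the questions of growth over infinite time and of genericity.
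\item Deng and Zillinger \cite{DZ} linearized around the wave $c\cos(x-ty)$ and discarded a transport term. For $0<c<0.2$, some Gevrey $2$ radius and any $s$, they obtained solutions of this model that converge in $H^s$ and in no smaller Sobolev space. Related linear results for other equations are in \cite{Z1,Z2,KZ}. Luo \cite{Luo} recently constructed infinitely many nonlinear cascades for the Vlasov--Poisson system.
\item Haynes \cite{Hay} observed in the physics literature that sheared waves eventually become barotropically unstable. Li and Lin \cite{LL} proved that certain oscillatory shears near Couette flow are unstable.
\end{itemize}
We show that an echo chain is an instability of the kind considered in the last item. At time $t$ and on the scale $1/t$, the wave together with Couette flow looks like the shear $Y-c\sin Y$. A resonant mode $k\approx\eta/t$ perturbs this shear with the slowly decreasing wave number $\alpha=\eta/t^2$.

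Let $\omega(t,x,y)=\Omega(t,x+ty,y)$, $\Delta_t=\p_x^2+(\p_y-t\p_x)^2$ and $\{a,b\}=\p_xa\,\p_yb-\p_ya\,\p_xb$. Then \eqref{eq:euler} becomes
\begin{equation}\label{eq:nl}
\p_t\omega+\{\Delta_t^{-1}\omega,\omega\}=0,
\end{equation}
and $c\cos x$ is a stationary solution. We treat its linearization and the model of \cite{DZ} together, and distinguish them by a parameter $\beta$:
\begin{align}
\p_t\omega+c\sin(x)\,\p_y\Big(\Delta_t^{-1}+\frac1{1+t^2}\Big)\omega&=0&&(\beta=1),\label{eq:lin}\\
\p_t\omega+c\sin(x)\,\p_y\Delta_t^{-1}P_{\neq}\omega&=0&&(\beta=0).\label{eq:model}
\end{align}
Here $P_{\neq}$ removes the mode $k=0$, which is also left out of the stream function in \cite[Section 2]{DZ}. In \eqref{eq:lin} the mean flow $\bar v=-\p_y^{-1}\langle\omega\rangle_x$ displaces the wave at a linear rate. As in \cite{BM} we remove this drift and consider the profile
\[
f(t)=\omega(t)-\beta c\sin(x)\int_0^t\bar v(t')\,dt' .
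\]
Both equations decouple in $\eta$. Let $G(\eta)$ be the supremum over $t\ge0$ of the norm of the map $\tilde\omega(0,\cdot,\eta)\mapsto\tilde f(t,\cdot,\eta)$ on $\ell^2(\Z)$, and set
\[
\kappa=\kappa(c)=\limsup_{\eta\to\infty}\eta^{-1/2}\log G(\eta).
\]
For $\alpha>0$ consider the equation
\begin{equation}\label{eq:ray}
\phi''=(\alpha^2+V_z)\phi\ \text{ on }\R,\qquad V_z(x)=\frac{c\sin x}{U(x)-z},\qquad U(x)=x-\beta c\sin x .
\end{equation}
If $\beta=1$, this is the Rayleigh equation of $U$. We call $z$ \emph{unstable} if $\im z>0$ and \eqref{eq:ray} has a nonzero solution in $H^1$. Let $\mu(\alpha)$ be the largest imaginary part of an unstable $z$, or $0$ if there is none, and let
\[
\kappa_0=\int_0^\infty\mu(\alpha)\,\frac{d\alpha}{2\sqrt\alpha}.
\]
The Gevrey $2$ spaces $X_\lambda\subset\mathcal G_\lambda$ of radius $\lambda$ are defined in Section \ref{sec:not}.

\begin{thm}[Summary, linear equations]\label{thm:lin}
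Let $\beta\in\{0,1\}$ and let $c\neq0$ be any real number.
\begin{enumerate}
\item It holds that $0<\liminf_{\eta\to\infty}\eta^{-1/2}\log G(\eta)\le\kappa\le\kappa_0<\infty$.
\item Suppose that
\begin{equation}\label{eq:range}
\beta=1\text{ and }|c|<1,\qquad\text{or}\qquad\beta=0\text{ and }|c|\le\tfrac14 .
\end{equation}
Then $G(\eta)=\exp\big((\kappa_0+o(1))\sqrt\eta\big)$ as $\eta\to\infty$, so $\kappa=\kappa_0$. Moreover, $\kappa(c)\sim\sqrt{2\pi|c|}$ as $c\to0$.
\item If $0\le\lambda'<\lambda-\kappa$, then $f(t)$ converges in $\mathcal G_{\lambda'}$ for all data in $\mathcal G_\lambda$.
\item If $0<\lambda<\kappa$ and $s\in\R$, there are data in $X_\lambda$ for which $f(t)$ converges in $H^s$ and is unbounded in $H^\sigma$ for every $\sigma>s$. If $s\geq0$, the velocity field of $f$ converges in $L^2$ to a shear flow.
\end{enumerate}
\end{thm}

This extends the main theorem of \cite{DZ} to all amplitudes, to the exact linearization, and to all radii up to the critical one. For $|c|<1$ the shear $y-c\sin y$ is monotone, which explains the range in \eqref{eq:range}. We also find that the modified exponent of \cite{DZ} is caused by the discarded term. For \eqref{eq:lin} the gain per echo is asymptotically $\pi|J_1(c)|\,\eta/k^2$, with exponent $1$, whenever the Bessel function $J_1$ does not vanish at $c$ (Proposition \ref{prop:long}).

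The instability persists in the nonlinear problem, with no loss of radius.

\begin{thm}[Summary, nonlinear equations]\label{thm:nl}
Let $c\ne0$ and $0<\lambda<\kappa(c)$, with $\beta=1$. There are $\delta>0$ and a dense $G_\delta$ set of $g\in X_\lambda$ with the following property. The solution of \eqref{eq:nl} with data $c\cos x+g$ satisfies
\[
\|P_{|k|\ge\delta t_n}\omega(t_n)\|_{L^2(\T\times[y_n,y_n+1])}\ge\delta
\]
for some $t_n\to\infty$ and $y_n\in\R$. In particular, $\omega(t)-c\cos x$ is unbounded in $H^\sigma_xL^2_y$ for every $\sigma>0$, and there is no function $\Phi(t,y)$ for which $\omega(t,x+\Phi(t,y),y)-c\cos x$ converges in $L^2$.
\end{thm}

Compared with \cite{DM}, the data are in the class $2$ itself, any positive Sobolev index grows, and the growth is generic and unbounded. On the other hand, our background wave does not decay in $y$, so the result of \cite{DM} is not a special case. Section \ref{sec:disc} lists what we do not prove.

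The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:wp} controls the times before and after the main part of the chain.
\item Section \ref{sec:ray} relates a single echo to \eqref{eq:ray} and locates the unstable modes.
\item Section \ref{sec:chain} concatenates the echoes and proves Theorem \ref{thm:lin}.
\item Section \ref{sec:nl} proves Theorem \ref{thm:nl}.
\end{itemize}

\subsubsection{Notation}\label{sec:not}
\begin{itemize}
\item $\tilde g(k,\eta)$ is the Fourier transform of $g$, and $P_{|k|\ge N}$ is the projection onto the indicated frequencies in $x$.
\item As in \cite{DZ}, $\mathcal G_\lambda$ has the norm $\|e^{\lambda|\eta|^{1/2}}\tilde g\|_{L^2}$. The Banach space $X_\lambda$ consists of the real functions for which
\[
\big\|e^{\lambda\max(|\eta|,\,|k|/(1+2|c|))^{1/2}}\tilde g\big\|_{L^2}+\|\eta^{-1}\tilde g(0,\eta)\|_{L^2}<\infty .
\]
Its elements are Gevrey $2$ in both variables and have finite energy.
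\item Constants may depend on $c$ and on other fixed parameters, but never on $\eta$. Unlabeled norms are $\ell^2$ or $L^2$ norms, or the corresponding operator norms.
\item The shift $x\mapsto x+\pi$ and complex conjugation allow us to assume $c>0$ and $\eta>0$.
\end{itemize}

\section{Wellposedness and Large Times}\label{sec:wp}

Fix $\eta$, and let $w_k(t)=\tilde\omega(t,k,\eta)$ and $(\A w)_k=w_{k-1}-w_{k+1}$. Equations \eqref{eq:lin} and \eqref{eq:model} read
\begin{equation}\label{eq:ode}
\dot w=\frac{c\eta}2\A\,b(t)w,\qquad b_k=d_k-\frac\beta{1+t^2},\qquad d_k=\frac1{k^2+(\eta-kt)^2},
\end{equation}
except that $d_0=0$ if $\beta=0$. The diagonal operator $b(t)$ is bounded, so there is a real propagator $S(t,t')$. The Cauchy--Schwarz inequality gives $\eta^2d_k\le1+t^2$. Since $\A$ is antisymmetric and $\|\A\|=2$,
\begin{equation}\label{eq:energy}
\frac d{dt}\|w\|\le c\|\eta d\,w\|\le c\,\frac{1+t^2}\eta\|w\| .
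\end{equation}

The Hamiltonian structure lets us move growth back to the initial time.

\begin{lem}[Duality]\label{lem:dual}
For all $t',t''$ we have $\|S(t'',t')\A\|\le2\|S(t'',0)\|\,\|S(t',0)\|$.
\end{lem}
\begin{proof}
Let $S=S(t,0)$. Because $\A b\A+\A(\A b)^T=0$, the operator $S^{-1}\A(S^{-1})^T$ is constant in time. Hence $S^{-1}\A=\A S^T$, and $S(t'',t')\A=S(t'',0)\A S(t',0)^T$.
\end{proof}

\begin{lem}[Large times]\label{lem:late}
In $\ell^2$, with or without a weight $\langle k,\eta\rangle^s$, the vector $\tilde f(t)=\tilde f(t,\cdot,\eta)$ converges as $t\to\infty$, and
\[
C^{-1}\sup_{t\le2\eta}\|w(t)\|\le\sup_{t\ge0}\|\tilde f(t)\|\le C\sup_{t\le2\eta}\|w(t)\| .
\]
For $\eta$ in a bounded set, the right-hand side is at most $C\|w(0)\|$.
\end{lem}
\begin{proof}
The operator $\A$ is bounded in these norms uniformly in $\eta$. We have $\tilde f=w-h(e_1-e_{-1})$ with $h=\frac{\beta c}{2\eta}\int_0^tw_0$, and $\tilde f_0=w_0$. For $t\le2\eta$ we have $|h|\le c\sup|w_0|$, so the suprema of $\|w\|$ and $\|\tilde f\|$ over $[0,2\eta]$ are comparable.

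Let $b'$ be $b$ with $d_0$ replaced by $0$. Then
\[
\p_t\tilde f=\frac{c\eta}2\A b'\tilde f+\frac{c\eta h}2\A(b_1e_1-b_{-1}e_{-1}).
\]
For $t\ge2\eta$ we have $|b'_k|\le5/(1+t^2)$. If $\beta=1$, the two terms of $b_{\pm1}$ cancel to leading order, and $|b_{\pm1}|\le10\eta t/(1+t^2)^2$. Also $|\eta h|\le\beta ct\sup|\tilde f_0|$. Therefore
\[
\|\p_t\tilde f(t)\|\le\frac{C\eta}{1+t^2}\sup_{t'\le t}\|\tilde f(t')\|,
\]
and the coefficient has a bounded integral over $[2\eta,\infty)$. Gronwall's lemma gives the bound and the convergence. The last claim follows from $\eta|b_k|\le(1+t^2)/\eta+\eta$.
\end{proof}

For $n\ge0$ let $t_n=\eta/(n+\frac12)$ and $\alpha_n=n^2/\eta$. For $n\geq1$, the interval $[t_n,t_{n-1}]$ contains the resonance of the mode $n$. On it we set $\sigma=n-\eta/t\in[-\frac12,\frac12]$ and $u_j=w_{n+j}$, so that
\begin{equation}\label{eq:step}
\p_\sigma u=\frac c2\A Bu,\qquad B_j=t^2b_{n+j}=\frac1{(n+j)^2/t^2+(j+\sigma)^2}-\frac{\beta t^2}{1+t^2}.
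\end{equation}
If $\beta=0$, the entry with $n+j=0$ is zero instead. Since $n/t\ge\alpha_n/2$, the following lemma applies with $\alpha=\alpha_n$. Its weight is of the type introduced in \cite{BM}.

\begin{lem}[Single resonance bound]\label{lem:single}
Let $m=(\alpha^2+\sigma^2)^{-1/2}$. Suppose that $|B_j|\le4$ for $j\ne0$ and $|B_0|\le4m^2+1$. Then all propagators of $\p_\sigma u=\frac c2\A Bu$ within $[-\frac12,\frac12]$ have norm at most $(2+c/\alpha)^C$, where $C$ is bounded for bounded $c$.
\end{lem}
\begin{proof}
Let $u^\perp=(u_j)_{j\neq0}$, $\varpi=1+cm$ and $N=\varpi|u_0|+\|u^\perp\|$. Then $\|u\|\le N\le2(1+c/\alpha)\|u\|$, and
\[
|N'|\le\Big(\frac{|\varpi'|}\varpi+4c\varpi+5c+\frac{4cm^2}\varpi\Big)N .
\]
The first term has integral at most $2\log(1+c/\alpha)$. Next, $c^2\int m\le Cc^2\log(2+1/\alpha)\le C\log(2+c/\alpha)$. Finally, $cm^2/\varpi\le\min(m,c\sigma^{-2})$. Splitting at $|\sigma|=c$ bounds the integral of this minimum by $C\log(2+c/\alpha)$.
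\end{proof}

Multiplying these bounds, we get for $t_n\le t'\le t\le2\eta$ and $n\le\eps\sqrt\eta$ that
\begin{equation}\label{eq:tail}
\log\|S(t,t')\|\le C\sqrt\eta\int_0^\eps\log(2+c/r^2)\,dr .
\end{equation}
By \eqref{eq:energy} and \eqref{eq:tail}, the times outside $[\eps\sqrt\eta,\sqrt\eta/\eps]$ contribute to $\eta^{-1/2}\log G$ an amount that tends to $0$ with $\eps$.

\section{Echoes and the Rayleigh Equation}\label{sec:ray}

\subsection{The frozen problem}
Let $S_n$ be the map $(w_{n+j}(t_n))_j\mapsto(w_{n-1+j}(t_{n-1}))_j$. We compare it with the map $M(\alpha):(u_j(-\frac12))_j\mapsto(u_{j-1}(\frac12))_j$ defined by
\begin{equation}\label{eq:frozen}
\p_\sigma u=\frac c2\A\,B^\alpha(j+\sigma)u,\qquad B^\alpha(p)=\frac1{\alpha^2+p^2}-\beta .
\end{equation}

\begin{lem}[One echo]\label{lem:floquet}
\begin{enumerate}
\item $S_n=M(\alpha_n)+O(\eta^{-1/2})$ in norm, uniformly for $\alpha_n$ in compact subsets of $(0,\infty)$.
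\item The spectrum of $M(\alpha)$ outside the closed unit disc is discrete. It consists of the numbers $e^{-iz}$ with $z$ unstable.
\item The spectral radius of $M(\alpha)$ is $e^{\mu(\alpha)}$. The function $\mu$ is continuous, and
\begin{equation}\label{eq:mubound}
0\le\mu(\alpha)\le\min\big(c\alpha^{-2},\,C\log(2+c/\alpha)\big).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
\underline{Ad (1):} We have $(n+j)/t=\alpha_n+O(\langle j\rangle\eta^{-1/2})$. The first denominators in \eqref{eq:step} and \eqref{eq:frozen} are both at least $\langle j\rangle^2/C$. So the coefficients differ by $O(\eta^{-1/2})$ uniformly in $j$, including the entry $j=-n$.

\underline{Ad (2):} The diagonal operator $B^\alpha+\beta$ is compact. By Duhamel's formula, $M(\alpha)$ is a compact perturbation of a unitary operator, which gives discreteness.

Suppose that $M(\alpha)u(-\frac12)=e^{-iz}u(-\frac12)$ with $\im z>0$. Then $F(j+\sigma)=e^{iz\sigma}u_j(\sigma)$ is continuous on $\R$, lies in $H^1$, and solves
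\[
F'(p)=izF(p)+\tfrac c2\big[(B^\alpha F)(p-1)-(B^\alpha F)(p+1)\big].
\]
Put $g(x)=\int e^{-ipx}F(p)\,dp$ and $\phi=(\alpha^2-\p_x^2)^{-1}g$. The equation becomes $(x-z)g+c\sin(x)(\phi-\beta g)=0$, which is \eqref{eq:ray}. Conversely, if $\phi\in H^1$ solves \eqref{eq:ray}, then $g=-V_z\phi$ satisfies $\langle x\rangle g\in L^2$. Thus $F\in H^1$, and the steps can be reversed.

\underline{Ad (3):} The essential spectrum is a nonempty subset of the unit circle, so the spectral radius is $e^\mu$. The map $\alpha\mapsto M(\alpha)$ is norm continuous. The spectral radius is upper semicontinuous and isolated eigenvalues are stable, so $\mu$ is continuous. The bounds follow from the antisymmetry of $\A$ and from Lemma \ref{lem:single}.
\end{proof}

Translating $x$ by $2\pi$ shows that instability depends only on $q=e^{iz}$, which ranges over the punctured unit disc.

\subsection{Long waves}
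\begin{prop}[Instability at every amplitude]\label{prop:long}
Let $\beta=1$ and $c>0$. Then $\mu(\alpha)\to\infty$ as $\alpha\to0$. If $J_1(c)\ne0$, then $e^{\mu(\alpha)}\sim\pi|J_1(c)|/\alpha$.
\end{prop}
\begin{proof}
Let $\im z$ be large, $x_0=\re z$ and $Y=U-z$. The functions $Y$ and $\phi_\pm=Y\int_x^{\pm\infty}Y^{-2}$ solve \eqref{eq:ray} with $\alpha=0$. Since $Y=x-z+O(1)$, we have $\phi_\pm=1+O(1/\im z)$ uniformly on $\pm(x-x_0)\ge0$. Moreover, $\phi_-'\phi_+-\phi_-\phi_+'=-I$, where
\[
I=\int_\R\frac{dx}{(U-z)^2}=-\sum_{n\ge1}nq^n\int_0^{2\pi}e^{-inU}dx=-2\pi\sum_{n\ge1}nJ_n(nc)q^n .
\]
Here we used $\sum_{j\in\Z}(\zeta+2\pi j)^{-2}=-\sum_{n\ge1}ne^{-in\zeta}$ for $\im\zeta<0$.

Let $\phi_0=\phi_\pm/\phi_\pm(x_0)$ on $\pm(x-x_0)\ge0$. This function is Lipschitz and equals $1+O(1/\im z)$. It satisfies $-\phi_0''+V_z\phi_0=\mathcal E\delta_{x_0}$ with $\mathcal E=-I/(\phi_+\phi_-)(x_0)$. Hence $\phi=\phi_0\psi$ solves \eqref{eq:ray} if and only if
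\[
\mathcal L\psi+\mathcal E\psi(x_0)\delta_{x_0}=0,\qquad\mathcal L\psi=-(\phi_0^2\psi')'+\alpha^2\phi_0^2\psi .
\]
Equip $H^1$ with the norm $(\|\psi'\|^2+\alpha^2\|\psi\|^2)^{1/2}$. As a map from $H^1$ to its dual, $\mathcal L$ differs from the isometry $\alpha^2-\p_x^2$ by $O(1/\im z)$. So it is invertible, and $(\mathcal L^{-1}\delta_{x_0})(x_0)=(1+O(1/\im z))/(2\alpha)$. Therefore $z$ is unstable if and only if
\begin{equation}\label{eq:disp}
(1+e(\alpha,q))\,I(q)=2\alpha,
\end{equation}
where $e$ is continuous in $q$ and $e=O(1/\im z)$ uniformly in $\alpha$.

The function $I$ is not identically zero. Otherwise $U$ would preserve Lebesgue measure on $\T$, whereas it shortens any interval on which $|U'|<1$. Thus, for each small $\varrho$, the left side of \eqref{eq:disp} has a positive winding number on $|q|=\varrho$. It is continuous on $|q|\le\varrho$ and vanishes at $0$. So for all small $\alpha$, \eqref{eq:disp} has a root with $0<|q|<\varrho$. This proves $\mu\to\infty$. The asymptotics follow by inserting the root of least modulus into \eqref{eq:disp}.
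\end{proof}

\subsection{Counting the unstable modes}
We use a Nyquist argument in the manner of Penrose \cite{Pen}. It needs the following facts about the regularized determinant $\det_2(1+\mathcal K)$ of a Hilbert--Schmidt operator \cite[Chapter 9]{Sim}. It is continuous and analytic in $\mathcal K$. It equals $\prod(1+\lambda_i)e^{-\lambda_i}$ over the eigenvalues of $\mathcal K$, and it vanishes exactly when $1+\mathcal K$ has a kernel. If $\mathcal P$ has rank one, then $\det_2(1+\mathcal K+\gamma\mathcal P)e^{\gamma\operatorname{tr}\mathcal P}$ is affine in $\gamma\in\mathbb C$, as one sees by finite rank approximation.

\begin{prop}[A single unstable mode]\label{prop:count}
If $\beta=0$, then for every $c>0$ there is an $\alpha$ with $\mu(\alpha)>0$. If \eqref{eq:range} holds, there is $\alpha_c\in(0,\infty)$ such that exactly one $q$ is unstable for $\alpha<\alpha_c$, and none for $\alpha\ge\alpha_c$.
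\end{prop}
\begin{proof}
Assume $\beta c<1$, so that $U$ is a diffeomorphism.

\underline{The determinant.} Let $R=(\alpha^2-\p_x^2)^{-1/2}$. A computation in Fourier variables gives
\[
\|RVR\|_{HS}^2=\frac1{2\pi\alpha}\int\frac{|\hat V(p)|^2}{4\alpha^2+p^2}\,dp .
\]
The function $(\xi-z)^{-1}$ has Fourier transform $2\pi ie^{-ipz}1_{p<0}$, so it extends continuously to $\im z\ge0$ with values in $H^{-1}$. Substituting $\xi=U(x)$, we see that the same holds for $V_z$. Define the smooth, odd, periodic function $\Gamma(\xi)=\sum\Gamma_n\sin n\xi$ by $\Gamma(U(x))=c\sin x/U'(x)$. For $\im z>0$ the improper integral of $V_z$ is $\tau(q)=\pi\sum\Gamma_nq^n$. Set
\[
E(q)={\det}_2(1+RV_zR)\,e^{\tau(q)/(2\alpha)} .
\]
This function is analytic in the punctured disc and continuous up to $|q|=1$. It tends to $1$ as $q\to0$, because $V_z\to0$ in $L^2$. Its zeros in the disc are the unstable $q$. The identity $V_{-\bar z}(x)=\overline{V_z(-x)}$ shows that $E$ is real on $[-1,1]$.

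The potential $V_\pi$ is real, bounded and decaying. Let $-\alpha_c^2\le0$ be the bottom of the spectrum of $-\p_x^2+V_\pi$.

\underline{The first claim.} If $\beta=0$, then $\int V_\pi=-\pi c<0$. The test functions $e^{-\eps|x-\pi|}$ show that $\alpha_c>0$. The ground state is simple and isolated. For $\alpha$ slightly below $\alpha_c$, the operator $1+RV_\pi R$ therefore has one negative eigenvalue and no kernel. Thus $E(-1)<0<E(0)$, and $E$ has a zero.

\underline{Boundary values.} Now assume \eqref{eq:range}. Let $z$ be real and $x_z=U^{-1}(z)$. Then $V_{z+i0}=V^0+i\pi\Gamma(z)\delta_{x_z}$, where $V^0$ is the real principal value, and $\im\tau=\pi\Gamma(z)$. We claim that
\begin{equation}\label{eq:hardy}
\int|\phi'|^2+V^0|\phi|^2\ge0\qquad\text{if }\phi\in H^1\text{ and }\phi(x_z)=0 .
\end{equation}
By density we may assume that $\phi$ is compactly supported away from $x_z$. For $\beta=1$ the integral equals $\int|\phi'-\frac{U'}{U-z}\phi|^2$. For $\beta=0$ we use that, for $r>0$,
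\[
\Big|\int_r^\infty\frac{e^{i\xi}}\xi\,d\xi\Big|=\Big|\int_0^\infty\frac{e^{-\xi}}{r+i\xi}\,d\xi\Big|\le\frac1r .
\]
So on each side of $z$ the potential has a primitive bounded by $c/|x-z|$. Integration by parts and Hardy's inequality give $|\int V^0|\phi|^2|\le4c\|\phi'\|^2$, which proves \eqref{eq:hardy}.

The operator $\mathcal P=R\delta_{x_z}R$ is nonnegative, has rank one and has trace $1/(2\alpha)$. By \eqref{eq:hardy}, the form of $1+RV^0R$ is coercive on $\ker\mathcal P$. Taking a Schur complement, we find $\gamma_0\in\R$ such that $1+RV^0R+\gamma\mathcal P$ is positive definite for $\gamma>\gamma_0$, singular for $\gamma=\gamma_0$, and indefinite for $\gamma<\gamma_0$. The affine function
\[
\gamma\mapsto{\det}_2(1+RV^0R+\gamma\mathcal P)\,e^{(\re\tau+\gamma)/(2\alpha)}
\]
is therefore $E_1(\gamma-\gamma_0)$ with $E_1>0$. Evaluating at $\gamma=i\pi\Gamma(z)$ gives
\begin{equation}\label{eq:bdry}
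E(e^{iz})=E_1\,(i\pi\Gamma(z)-\gamma_0).
\end{equation}

\underline{Conclusion.} Since $\Gamma>0$ on $(0,\pi)$, the harmonic function $\im E$ is positive on the open upper semicircle. It vanishes on the diameter. Hence it is positive in the upper half disc, and Hopf's lemma gives $E'>0$ on $(-1,1)$. So $E$ has at most one zero. As $E(0)=1$, such a zero lies in $(-1,0)$, and it exists exactly when $E(-1)<0$. By \eqref{eq:bdry} at $z=\pi$, this means that $1+RV_\pi R$ is indefinite, that is, $\alpha<\alpha_c$. Finally, $\alpha_c>0$ by the first claim or by Proposition \ref{prop:long}.
\end{proof}

\begin{lem}[Small amplitudes]\label{lem:small}
As $c\to0$ we have $\kappa_0\sim\sqrt{2\pi c}$.
\end{lem}
\begin{proof}
Fix $z$ with $\im z>0$, and let $\alpha=ca$ with $a$ fixed. After a dilation, $RV_zR$ is the operator associated with the wave number $a$ and the potential $c^{-2}V_z(\cdot/c)$. This potential has Fourier transform $c^{-1}\hat V_z(cp)$. Now $V_z-c\sin x/(x-z)$ is $O(c^2)$ in $L^1$. The Fourier transform of $\sin x/(x-z)$ is bounded, and it is continuous at $0$ with value $\pi q$. So the rescaled potential tends to $\pi q\delta_0$ in $H^{-1}$, and $E(q)\to1+\pi q/(2a)$. Since $E$ is increasing on $(-1,1)$, it follows that $\mu(ca)\to\log_+\frac\pi{2a}$.

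The potential $V_\pi$ has a primitive of size $O(c)$, so integration by parts gives $\alpha_c\le Cc$. Together with \eqref{eq:mubound}, this justifies dominated convergence:
\[
\frac{\kappa_0}{\sqrt c}\to\int_0^{\pi/2}\log\Big(\frac\pi{2a}\Big)\frac{da}{2\sqrt a}=\sqrt{2\pi}.\qedhere
\]
\end{proof}

\section{Echo Chains and Modified Scattering}\label{sec:chain}

For a compact interval $\mathcal I\subset(0,\infty)$, let $[t',t'']$ be the union of the intervals $[t_n,t_{n-1}]$ with $\alpha_n\in\mathcal I$. The next lemma is an adiabatic estimate, proved by the usual method of invariant cones.

\begin{lem}[Echo chain]\label{lem:chain}
As $\eta\to\infty$,
\[
\sup_{t\in[t',t'']}\eta^{-1/2}\log\|S(t,t')\|\le\int_{\mathcal I}\mu\,\frac{d\alpha}{2\sqrt\alpha}+o(1).
\]
Suppose that $0<\varrho_-<\varrho_+$ are continuous functions on $\mathcal I$, that $\varrho_+<e^\mu$, and that $M(\alpha)$ has no spectrum in the annulus $\varrho_-(\alpha)\le|\Lambda|\le\varrho_+(\alpha)$. Then
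\[
\eta^{-1/2}\log\|S(t'',t')\A\|\ge\int_{\mathcal I}\log\varrho_+\,\frac{d\alpha}{2\sqrt\alpha}-o(1).
\]
\end{lem}
\begin{proof}
We begin with the lower bound. Let $\Pi=\Pi(\alpha)$ be the Riesz projection of $M=M(\alpha)$ for the spectrum outside the annulus. Define
\[
N^+_\alpha(u)=\sum_{i\ge0}\varrho_+^i\|M^{-i}\Pi u\|,\qquad N^-_\alpha(u)=\sum_{i\ge0}\varrho_-^{-i}\|M^i(1-\Pi)u\| .
\]
By Cauchy's formula and compactness, these series converge geometrically, uniformly in $\alpha\in\mathcal I$ and $\|u\|\le1$. Hence $N^+_\alpha+N^-_\alpha$ is uniformly equivalent to the norm, and $|N^\pm_\alpha(u)-N^\pm_{\alpha'}(u)|\le o(1)\|u\|$ as $|\alpha-\alpha'|\to0$. By construction, $N^+_\alpha(Mu)\ge\varrho_+N^+_\alpha(u)$ and $N^-_\alpha(Mu)\le\varrho_-N_\alpha^-(u)$.

If $N^-_{\alpha_n}(u)\le N^+_{\alpha_n}(u)$, then Lemma \ref{lem:floquet}(1) gives
\begin{align*}
N^+_{\alpha_{n-1}}(S_nu)&\ge(\varrho_+(\alpha_n)-o(1))N^+_{\alpha_n}(u),\\
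N^-_{\alpha_{n-1}}(S_nu)&\le(\varrho_-(\alpha_n)+o(1))N^+_{\alpha_n}(u).
\end{align*}
(In the last step we keep the seminorms of index $\alpha_n$.) So the cones $\{N^-\le N^+\}$ are mapped into each other for large $\eta$.

At $\alpha=\max\mathcal I$, the set $\{N^-<N^+\}$ is open and nonempty. The operator $\A$ is unitarily equivalent to multiplication by $2i\sin x$, so it has dense range, and this set contains a fixed vector $\A u$. For large $\eta$ this vector lies in the first cone. Since $\A$ commutes with shifts of the index, $\log\|S(t'',t')\A\|\ge\sum_n\log(\varrho_+(\alpha_n)-o(1))-C$. This is a Riemann sum in the variable $\sqrt{\alpha_n}=n/\sqrt\eta$.

For the upper bound take $\Pi=0$ and $\varrho_-=e^{\mu}+\eps$. Then $N_\alpha^-$ is a norm, and each step increases it by a factor of at most $\varrho_-+o(1)$. Lemma \ref{lem:single} covers an incomplete last step. Finally let $\eps\to0$.
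\end{proof}

We also need growing data whose frequency in $x$ is under control.

\begin{lem}[Choice of data]\label{lem:data}
Let $0<\lambda_1<\kappa$. There are $K\ge1$ and arbitrarily large $\eta$ for which some unit vector $u$, supported in $|k|\le(1+2c)\eta$, satisfies
\[
\sup_{t\le K\sqrt\eta}\|1_{|k|\le\eta/2}\,S(t,0)u\|\ge e^{\lambda_1\sqrt\eta}.
\]
\end{lem}
\begin{proof}
Fix $\lambda'\in(\lambda_1,\kappa)$. By Lemma \ref{lem:late} and \eqref{eq:tail}, for large $K$ there are arbitrarily large $\eta$ with $\sup_{t\le K\sqrt\eta}\|S(t,0)\|\ge e^{\lambda'\sqrt\eta}$. From now on all suprema are over $t\le K\sqrt\eta$. For such times $\eta d_k\le C$, and $\eta d_k\le4/\eta$ if $|k|>\eta/2$. So \eqref{eq:energy} implies
\begin{equation}\label{eq:low}
\sup\|w\|\le2\|w(0)\|+C\sqrt\eta\,\sup\|1_{|k|\le\eta/2}w\| .
\end{equation}
After conjugation with the weight $e^{-|k|}$, the operator $\A$ has norm at most $2e$, and its symmetric part has norm at most $2\sinh1$. Hence
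\[
\frac d{dt}\|e^{-|k|}w\|\le\Big(\frac{c\eta\sinh1}{1+t^2}+C\Big)\|e^{-|k|}w\| .
\]
Note that $\frac\pi2\sinh1<2$. Thus unit data supported in $|k|>(1+2c)\eta$ satisfy $\|1_{|k|\le\eta/2}w\|\le e^{-\eta/2+C\sqrt\eta}$, and $\sup\|w\|\le3$ by \eqref{eq:low}. The growth therefore comes from data in $|k|\le(1+2c)\eta$. Applying \eqref{eq:low} to those data proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
\underline{Ad (1):} The integral $\kappa_0$ is finite by \eqref{eq:mubound}. Apply the upper bound of Lemma \ref{lem:chain} with $\mathcal I=[\eps^2,\eps^{-2}]$. Use \eqref{eq:energy} at earlier times, and \eqref{eq:tail} and Lemma \ref{lem:late} at later times. Letting $\eps\to0$ gives $\kappa\le\kappa_0$.

By Propositions \ref{prop:long} and \ref{prop:count}, $\mu(\alpha_*)>0$ for some $\alpha_*$. By discreteness there are constants $1<\varrho_-<\varrho_+<e^{\mu(\alpha_*)}$ whose annulus avoids the spectrum of $M(\alpha_*)$. This persists on an interval $\mathcal I$ around $\alpha_*$. Lemmas \ref{lem:chain}, \ref{lem:dual} and \ref{lem:late} now give $CG(\eta)^2\ge e^{\delta\sqrt\eta}$ for some $\delta>0$ and all large $\eta$.

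\underline{Ad (2):} Take $\mathcal I=[\eps,\alpha_c-\eps]$, $\varrho_-=e^{\mu/2}$ and $\varrho_+=e^{(1-\eps)\mu}$. By Proposition \ref{prop:count}, the lower bound of Lemma \ref{lem:chain} applies. The upper bound from (1), stopped at time $t'$, gives
\[
\eta^{-1/2}\log\|S(t',0)\|\le\int_{\alpha_c-\eps}^{\alpha_c}\mu\,\frac{d\alpha}{2\sqrt\alpha}+o(1).
\]
By Lemma \ref{lem:dual},
\[
\eta^{-1/2}\log\|S(t'',0)\|\ge(1-\eps)\int_{\mathcal I}\mu\,\frac{d\alpha}{2\sqrt\alpha}-\int_{\alpha_c-\eps}^{\alpha_c}\mu\,\frac{d\alpha}{2\sqrt\alpha}-o(1).
\]
Now let $\eps\to0$. The last statement is Lemma \ref{lem:small}.

\underline{Ad (3):} We have $G(\eta)\le Ce^{(\lambda-\lambda')\sqrt{|\eta|}}$ for all $\eta\ne0$. Each frequency converges by Lemma \ref{lem:late}, so dominated convergence applies.

\underline{Ad (4):} Let $\lambda<\lambda_1<\kappa$. Take frequencies $\eta_n\ge2^n$ with $\eta_{n+1}>\eta_n+1$, and vectors $u^n$, from Lemma \ref{lem:data}. Let $g_n$ be the real function of unit $L^2$ norm whose Fourier transform for $\eta>0$ is a multiple of $u^n_k1_{[\eta_n,\eta_n+\eps_n]}(\eta)$. Let $f_n$ be the corresponding profile. By Lemma \ref{lem:late}, $f_n(t)$ converges in $H^s$. By the same lemma and continuity in $\eta$, we can choose $\eps_n<1$ so small that
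\[
N_n:=\sup_t\|f_n(t)\|_{H^s}\ge C^{-1}\eta_n^{-|s|}e^{\lambda_1\sqrt{\eta_n}} .
\]
Since $\|g_n\|_{X_\lambda}\le Ce^{\lambda\sqrt{\eta_n}}$, the series $\sum g_n/(nN_n)$ converges in $X_\lambda$. We take its sum as data. The profiles $f_n$ have disjoint Fourier supports and $\sum n^{-2}<\infty$, so $f(t)$ converges in $H^s$. For $\sigma>s$ we have $\sup_t\|f(t)\|_{H^\sigma}\ge\eta_n^{\sigma-s}/n\to\infty$.

If $s\ge0$, then $f(t)$ converges in $L^2$ and has no frequencies $|\eta|<1$. So its mean flow converges. The other modes of the velocity tend to zero by dominated convergence, because $d_k\le1$ and $d_k\to0$ for $k\ne0$.
\end{proof}

\section{The Nonlinear Problem}\label{sec:nl}

In this section $\beta=1$. We write $v=(\bar v,0)+\nabla^\perp\Delta^{-1}P_{\neq}\Omega$, where the mean flow satisfies $\p_t\bar v=\langle v_2\Omega\rangle_x$. We consider data $c\cos x+g$, where either $g\in X_\lambda$, or $g$ is smooth, periodic in $y$ and of mean zero. Since $\|\Omega\|_{L^\infty}$ is conserved, the classical theory of the 2D Euler equations gives a unique global smooth solution. Both $\nabla\Omega$ and $\bar v$ are bounded on bounded time intervals.

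\subsection{A single nonlinear chain}
We expand in the amplitude as in Grenier \cite{Gre} and in \cite{DM}, and we recover derivatives from the velocity as in \cite{BGS,Lin}. We do not need the first term of the expansion to dominate. Instead we stop at a time where the largest suitably normalized term attains a maximum. This avoids sharp upper bounds for the higher harmonics.

\begin{prop}[Periodic perturbations]\label{prop:per}
Let $0<\lambda<\kappa$. There are $\delta>0$, $\lambda_2>\lambda$ and arbitrarily large $\eta$ with the following property. For some data
\[
g=a\re\sum_{|k|\le(1+2c)\eta}u_ke^{i(kx+\eta y)},\qquad\|u\|=1,\qquad0\le a\le e^{-\lambda_2\sqrt\eta},
\]
and some time $t_*\in[C^{-1}\sqrt\eta,C\sqrt\eta]$, the solution with data $c\cos x+g$ satisfies
\[
\|P_{|k|\ge\delta t_*}\omega(t_*)\|_{L^2(\T\times[0,1])}\ge2\delta,\qquad\sup_{t\le t_*}\|\nabla\Omega(t)\|_{L^\infty}\le C\eta .
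\]
\end{prop}
\begin{proof}
Fix $\lambda_1\in(\lambda,\kappa)$, and take $K,\eta,u$ from Lemma \ref{lem:data}. Let $T=\sqrt\eta$ and $\gamma=(\lambda_1-\lambda)/(2K)$, and fix $\eps\in(0,1)$ with $2c\eps^2\le\gamma$. We then choose an integer $N$, next a small $\eps_0$, and finally $\eta$ large. The letters $C$ and $p$ denote constants that are independent of $\eta$ and $\eps_0$.

For an integer $n$ let $\theta=\eta y+nx$. Then $w=\omega-c\cos x$ is a function of mean zero on $\T^2_{x,\theta}$. Norms and brackets in this proof refer to this torus, with normalized measure. The operator $\Psi=\eta\Delta_t^{-1}$ multiplies $e^{i(lx+j\theta)}$ by $-\eta/D$, where
\[
D=k^2+(j\eta-kt)^2,\qquad k=l+jn .
\]
Equation \eqref{eq:nl} becomes
\[
\p_tw+Lw+\{\Psi w,w\}=0,\qquad L=\frac{c\eta\sin x}{1+t^2}\p_\theta+c\sin(x)\,\p_\theta\Psi .
\]
Since $j^2\eta^2\le(1+t^2)D$, we have
\begin{equation}\label{eq:Psi0}
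\|\p_\theta\Psi w\|\le\frac{1+t^2}\eta\|w\| .
\end{equation}
Define $w_1(0)=\re\sum u_ke^{i(kx+\eta y)}$, $w_m(0)=0$ for $m\ge2$, and
\[
\p_tw_m+Lw_m=-Q_m,\qquad Q_m=\sum_{i=1}^{m-1}\{\Psi w_i,w_{m-i}\}.
\]
As functions of $(x,y)$, the $w_m$ do not depend on $n$. They contain only frequencies $|j|\le m$, so their Sobolev norms are controlled by derivatives in $x$. The first term of $L$ is antisymmetric, and therefore
\begin{equation}\label{eq:hier}
\begin{split}
\frac d{dt}\|\p_x^sw_m\|&\le c\|\p_\theta\Psi\p_x^sw_m\|+\|Q_m\|_{H^s}\\
&\quad+C\sum_{i<s}\Big(\frac\eta{1+t^2}\|\p_x^iw_m\|+\|\p_\theta\Psi\p_x^iw_m\|\Big).
\end{split}
\end{equation}

\underline{Step 1: the stopping time.} Let $\nu_m=\|\p_\theta\Psi w_m\|$, which does not depend on $n$. Define
\[
\rho=\max_{1\le m\le N}\ \max_{0\le t\le KT}e^{-\gamma t}\nu_m(t)^{1/m},
\]
and let the maximum be attained at $(m_*,t_*)$. We have $\frac d{dt}\|w_1\|\le c\nu_1$, and $\|w_1\|$ reaches $e^{\lambda_1T}/2$ by Lemma \ref{lem:data}. Hence, for large $\eta$,
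\[
\rho\ge\frac{e^{(\lambda_1-\gamma K)T}}{CT}\ge e^{\lambda_2T},\qquad\lambda_2:=\lambda+\tfrac14(\lambda_1-\lambda).
\]

We claim that $t_*\ge\eps T$. Take $n=0$ and $t\le\eps T$. By \eqref{eq:Psi0}, the first term on the right of \eqref{eq:hier} is at most $\gamma\|\p_x^sw_m\|$. The other terms involve fewer derivatives of $w_m$, or only $w_i$ with $i<m$. Their coefficients are $O(\eta)$, since $\|\Psi\|\le\eta$. Also $\|w_1(0)\|_{H^s}\le C\eta^s$. Induction on $m$, and on $s$ for fixed $m$, gives $\|w_m(t)\|_{H^s}\le T^pe^{m\gamma t}$ with $p=p(m,s)$. Thus $e^{-\gamma t}\nu_m^{1/m}$ is polynomially bounded in $T$ on $[0,\eps T]$, and so it is less than $\rho$ there.

\underline{Step 2: higher norms.} From now on $n=\lfloor\eta/t_*\rfloor$, $0\le t\le t_*$ and $\Theta=(1+t_*-t)^2$. We have
\begin{equation}\label{eq:Theta}
\frac\eta{1+t^2}\le\frac{2\Theta}{\eps^2},\qquad\|\Psi w\|_{H^{s+2}}\le C\Theta\|w\|_{H^s}.
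\end{equation}
The first bound follows from $\eps T\le t_*\le(1+t)(1+t_*-t)$. For the second, note that $|j|\le C\sqrt D/T$ and
\[
t_*l=k(t_*-t)+(kt-j\eta)+jt_*(\eta/t_*-n).
\]
These give $j^2+l^2\le C\Theta D/\eta$.

We claim that, for $m\le N$ and all $s$,
\begin{equation}\label{eq:claim}
\|w_m(t)\|_{H^s}\le C\Theta^p(\rho e^{\gamma t})^m,
\end{equation}
with $C$ and $p$ depending on $m$ and $s$. The initial data obey this bound, since $\rho$ exceeds every power of $\eta$. Bounds of this form are preserved by integration from $0$ to $t$, because $\Theta(t')\le\Theta(t)(1+t-t')^2$. We again use induction in \eqref{eq:hier}.
\begin{itemize}
\item By \eqref{eq:Theta} and the hypothesis for smaller $m$, all Sobolev norms of $Q_m$ obey the bound.
\item For $s=0$ the only other term is $c\nu_m\le c(\rho e^{\gamma t})^m$.
\item For $s\ge1$ the other terms are at most $C\Theta\|w_m\|_{H^{s-1}}$, by \eqref{eq:Theta}.
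\end{itemize}
This proves \eqref{eq:claim}.

\underline{Step 3: the remainder.} Let $0\le a\le a_*:=\eps_0/(\rho e^{\gamma t_*})$, and let $w$ be the solution with data $aw_1(0)$. Write $w=W+r$ with $W=\sum_{m\le N}a^mw_m$. Then $r(0)=0$ and
\[
\p_tr+Lr+\{\Psi(W+r),r\}+\{\Psi r,W\}=-\sum_{\substack{i,i'\le N\\ i+i'>N}}a^{i+i'}\{\Psi w_i,w_{i'}\}.
\]
We use the energy
\[
\|r\|_*^2=\sum_{i+i'\le3}\Theta^{-2i}\|\p_x^i\p_\theta^{i'}r\|^2 .
\]
Commuting $\p_x$ with the transport term of $L$ replaces $\p_x$ by $\p_\theta$ and costs a factor $\eta/(1+t^2)$. By \eqref{eq:Theta}, the weight absorbs this factor. The second term of $L$ is bounded by \eqref{eq:Psi0}, and $|\dot\Theta|\le2\Theta$. So the linear terms contribute at most $C_1\|r\|_*$ to $\frac d{dt}\|r\|_*$, where $C_1$ depends only on $c,K,\eps$. We now fix $N$ with $N\gamma\ge C_1+2$.

Let $Z(t)=\eps_0e^{-\gamma(t_*-t)}$, so that $a\rho e^{\gamma t}\le Z$. The standard $H^3$ commutator estimate for a divergence free transport field, together with \eqref{eq:Theta} and \eqref{eq:claim}, gives
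\[
\frac d{dt}\|r\|_*\le C_1\|r\|_*+C\Theta^p(Z+\|r\|_*)\|r\|_*+C\Theta^pZ^{N+1}.
\]
Note that $\Theta^pZ\le C\eps_0$. If $\eps_0$ is small, then as long as $\|r\|_*\le Z$ we have
\[
\frac d{dt}\|r\|_*\le(C_1+1)\|r\|_*+C\eps_0Z^N,\qquad\text{and hence}\qquad\|r\|_*\le C\eps_0Z^N .
\]
This closes the bootstrap, and $\|r(t_*)\|\le C\eps_0^{N+1}$. It also gives $\|w\|_{H^3}\le C$ on $[0,t_*]$. Since $tn\le\eta$, the chain rule then yields $\|\nabla\Omega\|_{L^\infty}\le C\eta$.

\underline{Step 4: the amplitude.} The function $\p_\theta\Psi W(t_*)$ is an $L^2$-valued polynomial of degree at most $N$ in $a/a_*\in[0,1]$. Its coefficient of order $m_*$ has norm $\eps_0^{m_*}\ge\eps_0^N$. Pair it with a unit vector in the direction of this coefficient, and use the equivalence of norms on scalar polynomials of degree at most $N$. This gives some $a\in[0,a_*]$ with $\|\p_\theta\Psi W(t_*)\|\ge c_N\eps_0^N$. For small $\eps_0$, Step 3 and \eqref{eq:Psi0} imply
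\[
\|\p_\theta\Psi w(t_*)\|\ge\tfrac12c_N\eps_0^N .
\]
The multiplier $|j|\eta/D$ is bounded by $C$. It is bounded by $4/\eta$ where $|k|\le\eta/(2t_*)$. So, for large $\eta$, the part of $w(t_*)$ in the frequencies $|k|>\eta/(2t_*)$ has norm at least $\eps_0^N/C$. These frequencies satisfy $|k|>t_*/(2K^2)$, so they do not include those of $c\cos x$. The period in $y$ is $2\pi/\eta<1$, and $a\le1/\rho\le e^{-\lambda_2T}$. The proposition follows.
\end{proof}

\subsection{Infinitely many chains}
It remains to localize the chains and to combine them by Baire's theorem. For earlier uses of this theorem in the study of norm growth, see \cite{Han,AS}.

\begin{lem}[Locality]\label{lem:loc}
Let $\Omega$ and $\Omega'$ be two solutions as above, both bounded by $M$. Suppose that $|\nabla\Omega|\le B$ on $[0,t]$. Then the distance
\[
\mathsf d(t)=\sup_{x,y}e^{-|y|/2}\big(|\Omega-\Omega'|+|\bar v-\bar v'|\big)
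\]
satisfies $\mathsf d(t)\le2\mathsf d(0)e^{C(M+B)t}$.
\end{lem}
\begin{proof}
The kernel of $\nabla^\perp\Delta^{-1}P_{\neq}$ is locally integrable and decays like $e^{-|y|}$. Hence $|v_2|,|v_2'|\le CM$ and $|v-v'|\le Ce^{|y|/2}\mathsf d$. Along the particle paths of the primed solution, $\Omega'-\Omega$ has derivative $(v-v')\cdot\nabla\Omega$, and the logarithm of the weight changes at a rate of at most $CM$. Moreover,
\[
|\p_t(\bar v-\bar v')|=|\langle v_2\Omega-v_2'\Omega'\rangle_x|\le CMe^{|y|/2}\mathsf d .
\]
So $\mathsf d(t)\le2\mathsf d(0)+C(M+B)\int_0^t\mathsf d$, and Gronwall's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
Take $\delta$ from Proposition \ref{prop:per}. Let $\mathcal O_m$ be the set of $g\in X_\lambda$ such that
\[
\|P_{|k|\ge\delta t}\omega(t)\|_{L^2(\T\times[y_0,y_0+1])}>\delta\qquad\text{for some }t>m\text{ and }y_0\in\R .
\]
This norm is unchanged if $\omega$ is replaced by $\Omega$. The norm of $X_\lambda$ controls the suprema of $g$ and of its mean flow. So $\mathcal O_m$ is open by Lemma \ref{lem:loc}. It suffices to show that it is dense.

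Let $g_0\in X_\lambda$, and take $g,\eta,t_*$ from Proposition \ref{prop:per}. Fix a real, compactly supported function $\chi$ with $\chi=1$ on $[-1,1]$ and $|\hat\chi(\xi)|\le Ce^{-|\xi|^{2/3}}$. Set
\[
g_1=\p_y\big(\chi(y/\eta^2)\,\p_y^{-1}g\big).
\]
On $|y|\le\eta^2$, the functions $g_1$ and $g$ agree, and so do their mean flows. For $|k|\le(1+2c)\eta$, the weight of $X_\lambda$ at the frequency $(k,\pm\eta+\xi)$ is at most $e^{\lambda\sqrt\eta+\lambda\sqrt{|\xi|}}$. Therefore
\[
\|g_1\|_{X_\lambda}\le C\eta\,e^{(\lambda-\lambda_2)\sqrt\eta}\to0\qquad(\eta\to\infty).
\]

Let $\Omega$ have the data $c\cos x+g$, and let $\Omega'$ have the data $c\cos x+g_1+g_0(x,y+y_0)$. Both are bounded uniformly in $\eta$ and $y_0$. The function $g_0$ and its mean flow vanish at infinity, so $\limsup_{y_0\to\infty}\mathsf d(0)\le Ce^{-\eta^2/2}$. Lemma \ref{lem:loc} with $B=C\eta$ gives
\[
\limsup_{y_0\to\infty}\mathsf d(t_*)\le C\exp\big(-\eta^2/2+C\eta^{3/2}\big).
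\]
For large $\eta$, and then large $y_0$, we thus have $t_*>m$ and
\[
\|P_{|k|\ge\delta t_*}\omega'(t_*)\|_{L^2(\T\times[0,1])}>\delta .
\]
Equation \eqref{eq:nl} is invariant under translations in $y$. Hence $g_0+g_1(x,y-y_0)\in\mathcal O_m$, which proves density.

By Baire's theorem, $\bigcap_m\mathcal O_m$ is a dense $G_\delta$ set, and its elements have the stated property. The remaining assertions follow because the norms $\|P_{|k|\ge N}\,\cdot\,\|_{L^2}$ are invariant under $x\mapsto x+\Phi(t,y)$, and tend to zero uniformly on compact subsets of $L^2$ as $N\to\infty$.
\end{proof}

\section{Discussion}\label{sec:disc}

The following points are not settled here.
\begin{itemize}
\item Outside the range \eqref{eq:range} the threshold $\kappa$ exists and is positive, but we only know that $\kappa\le\kappa_0$. Our lower bound needs a gap below the dominant unstable mode along the whole chain. The endpoint $\lambda=\kappa$ is open for every $c$.
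\item We do not prove nonlinear stability for $\lambda>\kappa$. So $\kappa$ is the exact linear threshold, but only a lower bound for the nonlinear one. Nor do we know whether the velocity converges for the solutions of Theorem \ref{thm:nl}.
\item The chains in Theorem \ref{thm:nl} are placed at heights that may tend to infinity, on a wave that fills the cylinder. The question of \cite{DM}, whether a localized perturbation of Couette flow can sustain infinitely many chains, is not answered by this construction.
\end{itemize}

\end{document}
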